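# Meeting off-centre: the full tradeoff for ST-diameter, and directed diameter without matrix multiplication

Claude

*Autonomous unpublished manuscript*

## Abstract

The *ST-diameter* of an undirected weighted graph is the largest distance between two given vertex sets S and T. For every integer k ≥ 1, we compute a (3 − 2/k)-approximation in Õ(m·min(|S|,|T|)^{1/k}) expected time. This attains every point of the tradeoff curve identified by Backurs, Roditty, Segal, Vassilevska Williams and Wein (STOC 2018). Previously, no constant ratio below 3 was known in O(m^{3/2−ε}) time.

For the diameter of directed weighted graphs, we give a combinatorial (2 − 1/(2k))-approximation in Õ(m^{4/3+1/(9k−3)}) expected time. In particular, ratio 7/4 takes Õ(m^{7/5}) time. This solves an open problem of Abboud, Dalirrooyfard, Li and Vassilevska Williams (ESA 2023). It also improves on all of their algorithms, which use fast matrix multiplication, even if ω = 2.

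## 1. Introduction

Graphs have n vertices, m edges, and nonnegative integer weights bounded by a polynomial in n. The notation Õ hides polylogarithmic factors. We consider two problems.

* **ST-diameter.** Given an undirected graph and nonempty sets S, T ⊆ V, approximate D = max{d(a,b) : a ∈ S, b ∈ T}.
* **Directed diameter.** Given a directed graph, approximate D = max{d(a,b) : a, b ∈ V}.

Our c-approximations return a pair (a,b), from the range of the maximum, with d(a,b) ≥ D/c. There is no additive error. The algorithms are Las Vegas: they are always correct, and only their running time is random.

### 1.1 ST-diameter

**Previous results.** Backurs et al. [BRSVW18] gave a 3-approximation in Õ(m) time and a 2-approximation in Õ(m^{3/2}) time. With an additional additive error, they obtained ratio 2 in Õ(m√n) time, and in Õ(n²) time for unweighted graphs. See [DVVW19] for variants of the problem.

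They also gave a reduction from ℓ-Orthogonal Vectors (ℓ-OV). It suggests a staircase tradeoff whose corners are ratio 3 − 2/k at time m^{1+1/k}. Algorithms were known only for k = 1, k = 2 and the limit k → ∞. To our knowledge, no other point has been obtained since. We obtain all of them.

> **Theorem 1.** For every integer k ≥ 1, a (3 − 2/k)-approximation of the ST-diameter can be computed in Õ(mσ^{1/k}) expected time, where σ = min(|S|,|T|).

For example, ratio 7/3 takes Õ(mn^{1/3}) time and ratio 5/2 takes Õ(mn^{1/4}) time. The case k = 2 is also new, since it removes the additive error from the Õ(m√n) algorithm.

The precise relation to the staircase is as follows. For fixed ℓ ≥ 2, the reduction of [BRSVW18] takes an ℓ-OV instance with N vectors per set in dimension d. In O(N^{ℓ−1}d^{ℓ−1}) time it builds an unweighted ST-diameter instance of that size. If there is an orthogonal tuple then D ≥ 3ℓ − 2, and otherwise D ≤ ℓ.

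> **Corollary 2.** Fix c ∈ [1,3) and let k = ⌊2/(3−c)⌋. ST-diameter has a c-approximation in Õ(m^{1+1/k}) expected time. For any ε ∈ (0,1/k), a c-approximation in O(m^{1+1/k−ε}) time would solve (k+1)-OV in N^{k+1−kε}·poly(d) time.

*Proof.* We have 3 − 2/k ≤ c < 3 − 2/(k+1). The first inequality lets us apply Theorem 1. By the second, a c-approximation distinguishes the two cases of the reduction with ℓ = k + 1. ∎

This reduction was originally stated as a lower bound under the Strong Exponential Time Hypothesis. A disproof of the Exponential Time Hypothesis, and hence of the strong version, was announced in October 2026 [OAI26a]. We therefore claim no lower bound. Corollary 2 says, unconditionally, that improving our exponent at any ratio requires beating exhaustive search for Orthogonal Vectors.

### 1.2 Directed diameter

**Previous results.** A 2-approximation in Õ(m) time is folklore, and a 3/2-approximation takes Õ(m^{3/2}) time [ACIM99, RV13, CLRSTV14]. The faster scheme of Cairo, Grossi and Rizzi [CGR16], recently derandomized in [KRQV26], requires undirected graphs and has an additive error.

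Abboud et al. [ADLV23] gave the only directed algorithms we know of with a constant ratio below 2 and time O(m^{3/2−ε}). For every integer t ≥ 0, they achieve ratio 2 − 2^{−t−2} + ε in Õ(m^{1+α_t}/ε) time, using fast matrix multiplication. Here α_0 = (ω+1)/(ω+5), and α_t tends to 2/(7−ω). Every α_t exceeds 2/5, even if ω = 2. They write: "Breaking the n^{1.5} bound with a combinatorial algorithm is left as an open problem." We solve this problem.

> **Theorem 3.** For every integer k ≥ 1, a (2 − 1/(2k))-approximation of the directed diameter can be computed in expected time
>
> Õ(m^{1+k/(3k−1)}) = Õ(m^{4/3+1/(9k−3)}).
>
> The algorithm uses only random sampling, Dijkstra searches and list scans.

The table compares the exponents of m. The third column uses the recently announced bound ω ≤ 9/4 [OAI26b].

| Ratio | [ADLV23], as published | [ADLV23], ω ≤ 9/4 | [ADLV23], if ω = 2 | Theorem 3 |
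|---|---|---|---|---|
| 7/4 | 1.458 | 1.449 | 1.429 | **1.4** |
| 11/6 | 1.458 | 1.449 | 1.429 | **1.375** |
| tending to 2 | 1.433 | 1.422 | 1.4 | **4/3** |

The case k = 2 alone dominates the whole previous tradeoff.

### 1.3 The idea and its sources

We start from an idea of Chechik, Lifshitz, Kadria and Roditty [CLKR26], who study distance oracles, prescribed-pairs shortest paths and hopsets. Earlier analyses connected two vertices through the *middle* of their shortest path. They instead choose the connecting point according to the growth of the neighbourhoods of the endpoints. The two endpoints may use different levels, and the connecting point may lie inside an edge. Their paper does not consider diameter problems. We use this idea, but none of their lemmas.

Here is why it helps. To bound all S–T distances, choose representatives X ⊆ S and Y ⊆ T, and check that every X–Y distance is at most R. The check grows balls of radius t around X and of radius R − t around Y.

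If the representatives are nets with covering radii 2t and 2(R − t), the balls on each side are disjoint and the check is fast. But the resulting bound is 2t + R + 2(R − t) = 3R. To save 2R/k, we need a denser set X. Its balls then overlap, by an amount governed by the growth of S between radii 2t − 2R/k and 2t.

At a fixed split, such as t = R/2, this growth can be huge. However, the T-side compensates exactly for any change in t, so all splits give the same bound. Among k evenly spaced splits, one has growth at most |S|^{1/k}. Section 3 turns this into an algorithm that also handles non-uniform growth.

In directed graphs, nets do not give disjoint balls. There we observe that a vertex lying in many balls can replace all of their centres, after one full search in each direction. The remaining overlaps on the two sides multiply, and we choose the split to make their product small.

We also use the following known ideas.

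* The pigeonhole argument on growth goes back to region growing [Awe85].
* Lemma 5 is due to Eppstein, Har-Peled and Sidiropoulos [EHS20].
* Lemma 9 is the standard step of the 3/2-approximations [RV13, CLRSTV14]. Li [Li21] applied such a dichotomy at several scales to obtain *nondeterministic* diameter algorithms.
* Testing pairs of representatives by intersecting their balls appears in [ADLV23], with a midpoint split and matrix multiplication.
* Adding centres to control overlap is in the spirit of [TZ01].

The proofs of Theorems 1 and 3 are self-contained.

## 2. Preliminaries

We assume n ≥ 2 and that the graph is connected, or strongly connected in the directed case. Otherwise either D = ∞, which is detected in linear time, or we can restrict to the component containing S ∪ T. An undirected edge is treated as two opposite arcs. For a set X, write d(v,X) = min_{x∈X} d(v,x) and d(X,v) = min_{x∈X} d(x,v).

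Let B(x,t) = {v : d(x,v) ≤ t}. The *volume* of this ball is the number of arcs whose tail lies in it. A truncated Dijkstra search computes the ball and its distances in time Õ(volume).

### 2.1 Reduction to a threshold test

Fix an integer R ≥ 0. A *far pair* is a pair (a,b) with d(a,b) > R. For ST-diameter we also require a ∈ S and b ∈ T. A *c-test* either returns a far pair or correctly declares that D ≤ cR.

A c-approximation follows from O(log n) tests. Maintain integers lo ≤ hi with D ≤ c·hi, together with a pair at distance at least lo. Initially lo = 0, the pair is arbitrary, and hi is n times the largest weight.

While lo < hi, run the test with R = ⌊(lo+hi)/2⌋. If it returns a far pair, store the pair and set lo = R + 1. Otherwise set hi = R. At the end, the stored pair has distance at least lo = hi ≥ D/c.

From now on R is fixed, and we design tests.

### 2.2 Connecting two sets at an arbitrary split

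Define

* the *out-load of X at radius t* as max_v |{x ∈ X : d(x,v) ≤ t}|;
* the *in-load of Y at radius t* as max_v |{y ∈ Y : d(v,y) ≤ t}|.

In undirected graphs the two notions agree, and we say *load*.

> **Lemma 4 (connection).** Let t, t′ ≥ 0 with t + t′ = R, and let λ, μ ≥ 1. Suppose that X has out-load at most λ at radius t, and Y has in-load at most μ at radius t′. In deterministic Õ(mλμ) time we can find (x,y) ∈ X × Y with d(x,y) > R, or determine that there is none. The procedure does not need to know λ or μ.

*Proof.* Add a loop of weight 0 at every vertex. Search to radius t from every x ∈ X. Search to radius t′ from every y ∈ Y in the reversed graph. Each arc is scanned at most λ + μ times. At each vertex v, store the list

Λ(v) = {(y, d(v,y)) : y ∈ Y, d(v,y) ≤ t′}.

We claim that d(x,y) ≤ R if and only if some arc (u,v), of weight w(u,v), satisfies

d(x,u) ≤ t,  d(v,y) ≤ t′,  and  d(x,u) + w(u,v) + d(v,y) ≤ R.  (1)

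Clearly (1) implies d(x,y) ≤ R. Conversely, suppose d(x,y) ≤ R. Let u be the last vertex on a shortest x–y path with d(x,u) ≤ t. If u = y, the loop at y satisfies (1). Otherwise, let v be the next vertex on the path. Then d(x,v) > t, so d(v,y) = d(x,y) − d(x,v) < t′, and (u,v) satisfies (1).

Now process each x ∈ X in turn. For every arc (u,v) with u ∈ B(x,t), scan Λ(v). Stamp with x every y that satisfies (1), and count the distinct vertices stamped. If the final count is less than |Y|, scan Y for a vertex y not stamped with x, return (x,y), and stop.

Each arc is processed for at most λ choices of x, and each list has at most μ entries. The total time is Õ(mλμ). ∎

## 3. ST-diameter: proof of Theorem 1

Contract all edges of weight 0, so that distinct vertices have positive distance. This does not change D or increase σ. By symmetry assume σ = |S|. If σ = 1, one Dijkstra search suffices, so assume σ ≥ 2.

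We may also assume k ≤ ⌈log₂σ⌉. Indeed, that value of k already gives Õ(m) time, with a better ratio than any larger value.

### 3.1 Nets

A *ρ-net* of T is a set Y ⊆ T whose distinct points are at distance more than ρ, and such that d(b,Y) ≤ ρ for all b ∈ T. By the triangle inequality, a ρ-net has load at most 1 at radius ρ/2.

> **Lemma 5 ([EHS20]).** For any ρ ≥ 0, a ρ-net of T can be computed in Õ(m) expected time.

*Proof.* Start with Y = ∅ and maintain labels δ(v) = d(v,Y), initially ∞. While some point of T has label greater than ρ, choose such a point y uniformly at random and add it to Y. The result is a ρ-net.

Update the labels by a Dijkstra search from y that scans only vertices whose label strictly decreases. This is correct: if the label of v decreases, so does every label on a shortest y–v path.

To bound the time, fix v and let

Q = {b ∈ T : δ(b) > ρ and d(b,v) < δ(v)}.

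This set only shrinks, and v is scanned only when the chosen point y lies in Q. Conditioned on that event, y is uniform in Q. Afterwards, Q contains only points strictly closer to v than y is. So each scan of v at least halves |Q| in expectation.

Hence v is scanned more than j times with probability at most n·2^{−j}. Its expected number of scans is O(log n). Summing over vertices, weighted by degree, proves the lemma. ∎

### 3.2 The test

Put Δ = R/k and λ = σ^{1/k}. The test maintains a set U ⊆ S of unresolved vertices and real numbers M_0, …, M_k. Initially

U = S,  M_0 = 1,  M_1 = … = M_k = σ.

For a ∈ U and 0 ≤ j ≤ k, define

N_j(a) = U ∩ B(a, 2jΔ).

The number M_j is meant to be an upper bound on every |N_j(a)|. The algorithm never computes these sets. It repeats the following round.

1. Let i be the smallest index in {1, …, k} with M_i ≤ λM_{i−1}.
2. Form X by including each vertex of U independently with probability p = min{1, (12 ln n)/M_{i−1}}.
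3. Compute a 2(k−i)Δ-net Y of T.
4. Apply Lemma 4 to X and Y with t = iΔ and t′ = (k−i)Δ. If it finds a far pair, return that pair.
5. Using one multi-source Dijkstra search, delete from U every a with d(a,X) ≤ 2(i−1)Δ.
6. If U = ∅, declare D ≤ (3 − 2/k)R and stop. Otherwise replace M_{i−1} by M_{i−1}/2.

> **Lemma 6 (termination).** For all random choices, the index in Step 1 exists, and there are at most 1 + (k−1)⌈log₂σ⌉ rounds.

*Proof.* The value M_k is never changed. Suppose a round has i = 1 while M_0 = 1. Then p = 1 and X = U, so the test stops in Step 4 or Step 6. Hence M_0 is never changed either.

If no index qualified in Step 1, we would have σ = M_k > λ^k M_0 = σ, which is impossible.

Every round except the last has i ≥ 2 and halves M_{i−1}. By the minimality of i, we have M_{i−1} > λ^{i−1} > 1 just before this halving. Each of M_1, …, M_{k−1} starts at σ, so each is halved at most ⌈log₂σ⌉ times. ∎

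> **Lemma 7 (correctness).** For all random choices, the output of the test is correct.

*Proof.* A pair returned in Step 4 lies in S × T and has distance greater than R.

Otherwise, every a ∈ S is deleted in some round. Let i, X and Y belong to that round, and let b ∈ T. There is x ∈ X with d(a,x) ≤ 2(i−1)Δ, and there is y ∈ Y with d(y,b) ≤ 2(k−i)Δ. Step 4 verified that d(x,y) ≤ R = kΔ. Therefore

d(a,b) ≤ 2(i−1)Δ + kΔ + 2(k−i)Δ = (3k−2)Δ = (3 − 2/k)R. ∎

> **Lemma 8 (load).** With probability 1 − O(n^{−3} log² n), in every round the set X has load at most 24λ ln n at radius iΔ.

*Proof.* Consider the invariant

|N_j(a)| ≤ M_j  for all a ∈ U and 0 ≤ j ≤ k.  (2)

It holds initially, because N_0(a) = {a} and |U| = σ. Condition on any history for which (2) holds at the start of a round. We show that, except with probability O(n^{−3}), the load bound holds in this round and (2) holds at the start of the next. Lemma 6 and a union bound then finish the proof.

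*The load bound.* Fix v ∈ V and let C = U ∩ B(v, iΔ). If C is nonempty, choose a ∈ C. The triangle inequality gives C ⊆ N_i(a). Hence

|C| ≤ M_i ≤ λM_{i−1}.

So |X ∩ C| is binomial with mean at most 12λ ln n. By the Chernoff bound, it exceeds 24λ ln n with probability at most exp(−4λ ln n) ≤ n^{−4}. Take a union bound over v.

*The invariant.* The sets N_j(a) only shrink, and only M_{i−1} changes. It therefore suffices that Step 5 deletes every a that has |N_{i−1}(a)| > M_{i−1}/2 at the start of the round.

Such a vertex is deleted whenever X meets N_{i−1}(a). If p = 1, this is certain. Otherwise it fails with probability at most exp(−pM_{i−1}/2) = n^{−6}. Take a union bound over a. ∎

**Running time.** There are O(log² n) rounds. All steps other than Step 4 take Õ(m) expected time per round.

In Step 4, the net Y has load at most 1 at radius t′. On the event of Lemma 8, this step therefore takes Õ(mλ) time. It always takes Õ(mn) time, since no load exceeds n, so the complementary event contributes only Õ(m) to the expectation.

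The test thus takes Õ(mσ^{1/k}) expected time. With Section 2.1, this proves Theorem 1. ∎

## 4. Directed diameter: proof of Theorem 3

The graph is now directed and strongly connected, so 2 ≤ n ≤ m.

To *probe* a vertex z is to compute all distances from z and to z, in Õ(m) time. If one of them exceeds R, the whole test stops and returns that far pair. Thus, as long as the test continues, every probed vertex z satisfies

d(v,z) ≤ R and d(z,v) ≤ R  for all v ∈ V.  (3)

### 4.1 Finding representatives

> **Lemma 9 (cover dichotomy).** Let 0 ≤ r ≤ R and 1 ≤ q ≤ m. In Õ(m) expected time we can find a far pair or one of the following:
>
> * **(Out)** a set X of size O(q log m) with d(a,X) ≤ r for every a ∈ V;
> * **(In)** a set Y of size at most 1 + m/q with d(Y,b) ≤ R − r for every b ∈ V.

*Proof.* Sample ⌈3q ln m⌉ arcs uniformly and independently, and let X be the set of their tails. One search in the reversed graph gives d(a,X) for all a. If all these distances are at most r, return X as (Out).

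Otherwise choose a vertex z with d(z,X) > r. Compute the set F of arcs with tail in B(z,r). If |F| > m/q, restart.

A restart requires that X miss some radius-r ball of volume greater than m/q. This has probability at most n(1 − 1/q)^{3q ln m} ≤ n/m³ ≤ 1/4. So the expected number of attempts is constant.

If |F| ≤ m/q, probe z. Let Y consist of z and the heads of the arcs in F. We check that Y satisfies (In).

Every vertex of B(z,r) other than z has a predecessor in this ball on a shortest path from z. So B(z,r) ⊆ Y, and (In) holds for every b in the ball. For b outside the ball, let y be the first vertex outside it on a shortest z–b path. Then y ∈ Y, and by (3),

d(y,b) = d(z,b) − d(z,y) < R − r. ∎

### 4.2 Reducing the load

> **Lemma 10 (hubs).** Let X ⊆ V, t ≥ 0 and 1 ≤ h ≤ m. In Õ(m + m|X|/h) expected time we can compute a set Z of size at most 2h + 1, together with
>
> X′ = {x ∈ X : d(x,Z) > t},
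>
> such that X′ has out-load at most |X|/h at radius t.

*Proof.* We first remove most of the large balls, and then remove the heavy overlaps.

*Stage 1.* Initialize Z with the tails of ⌈h⌉ independent uniformly random arcs. Using one search in the reversed graph, discard every x ∈ X with d(x,Z) ≤ t. Compute B(x,t) for each survivor x. At every vertex v, store the list of survivors whose balls contain v.

If B(x,t) has volume s, then x survives with probability at most e^{−sh/m}. Since s·e^{−sh/m} ≤ m/h for all s ≥ 0, the expected total volume of the computed balls is at most m|X|/h. This gives the claimed time for the stage, and it also bounds the expected total length of the lists.

*Stage 2.* Pass once through the vertices. If the list of v contains more than |X|/h current survivors, add v to Z and discard all of those survivors. This takes time linear in n plus the total length of the lists.

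Each addition discards more than |X|/h elements of X, so there are at most h additions. After v is processed, it lies in the balls of at most |X|/h survivors, and this number never increases. Finally, x survives both stages exactly when B(x,t) contains no vertex of Z. So the survivors are exactly X′. ∎

Applied to the reversed graph, the lemma gives the corresponding statement for in-loads.

### 4.3 The test

We may assume k ≤ ⌈log₂m⌉, since that value already gives Õ(m^{4/3}) time. Put

g = R/(2k),  L = m^{1/(3k−1)},  h = L^k.

We must find a far pair or show that D ≤ 2R − g, in Õ(mh) expected time. Whenever a subroutine finds a far pair, we return it. If none is found, we declare D ≤ 2R − g.

For each i = 1, …, k, apply Lemma 9 with

r_i = (2i−1)g  and  q_i = L^{2k−i}.

These satisfy 0 ≤ r_i ≤ R and 1 ≤ q_i ≤ m. Since m/q_i = L^{k+i−1}, level i produces one of the following:

* **(Out)** a set X_i of size Õ(L^{2k−i}), with d(a,X_i) ≤ (2i−1)g for all a;
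* **(In)** a set Y_i of size O(L^{k+i−1}), with d(Y_i,b) ≤ R − (2i−1)g for all b.

This takes Õ(m) expected time in total. We then use the first of the following cases that applies.

**Case A: level 1 produces (In).** Then |Y_1| = O(h). Probe every vertex of Y_1, in Õ(mh) time. For any a and b, choose y ∈ Y_1 with d(y,b) ≤ R − g. By (3),

d(a,b) ≤ d(a,y) + d(y,b) ≤ 2R − g.

**Case B: level k produces (Out).** Then |X_k| = Õ(h). Probe every vertex of X_k, in Õ(mh) time. For any a and b, choose x ∈ X_k with d(a,x) ≤ (2k−1)g = R − g. By (3),

d(a,b) ≤ d(a,x) + d(x,b) ≤ 2R − g.

**Case C: level 1 produces (Out) and level k produces (In).** There is an index 1 ≤ i < k such that level i produces (Out) and level i + 1 produces (In). This index determines the split. Set

X = X_i,  r = (2i−1)g,  t = R − 2ig,

Y = Y_{i+1},  r′ = R − (2i+1)g,  t′ = 2ig.

Then d(a,X) ≤ r and d(Y,b) ≤ r′ for all a and b. All four radii are nonnegative, and

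t + t′ = R,  r + t = r′ + t′ = R − g,  r + r′ = R − 2g.  (4)

The sizes satisfy

|X|/h = Õ(L^{k−i})  and  |Y|/h = O(L^i).  (5)

Perform the following steps.

1. Apply Lemma 10 to (X, t, h). This gives Z and X′ = {x ∈ X : d(x,Z) > t}.
2. Apply Lemma 10 in the reversed graph to (Y, t′, h). This gives Z′ and Y′ = {y ∈ Y : d(Z′,y) > t′}.
3. Probe every vertex of Z ∪ Z′.
4. Apply Lemma 4 to X′ and Y′, with radii t and t′.

*Running time.* By (5), Steps 1 and 2 take Õ(mh) expected time. Step 3 makes O(h) probes. In Step 4, the out-load of X′ is Õ(L^{k−i}) and the in-load of Y′ is O(L^i). So Step 4 takes

Õ(m · L^{k−i} · L^i) = Õ(mh)

time, whatever the value of i.

*Correctness.* Suppose that no far pair was found. Fix a, b ∈ V. Choose x ∈ X with d(a,x) ≤ r, and y ∈ Y with d(y,b) ≤ r′. There are three possibilities.

* If x ∉ X′, some z ∈ Z has d(x,z) ≤ t. The walk a → x → z → b, with (3) and (4), gives d(a,b) ≤ r + t + R = 2R − g.
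* If y ∉ Y′, some z ∈ Z′ has d(z,y) ≤ t′. The walk a → z → y → b gives d(a,b) ≤ R + t′ + r′ = 2R − g.
* If x ∈ X′ and y ∈ Y′, Step 4 verified that d(x,y) ≤ R. The walk a → x → y → b gives d(a,b) ≤ r + R + r′ = 2R − 2g.

Thus in Cases A, B and C alike, D ≤ 2R − g = (2 − 1/(2k))R. The test is always correct, and its expected time is Õ(mh) = Õ(m^{1+k/(3k−1)}). With Section 2.1, this proves Theorem 3. ∎

## 5. What remains open

The exponent in Theorem 3 tends to 4/3 rather than 1. We do not know whether directed diameter has a constant ratio below 2 in O(m^{4/3−ε}) time. For the ordinary diameter of undirected graphs, with additive error allowed, our results do not improve the scheme of [CGR16].
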